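\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rem}[thm]{Remark}
\renewcommand{\labelenumi}{\rm(\roman{enumi})}
\newcommand{\R}{\mathbb R}
\newcommand{\e}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\cW}{\mathcal W}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cS}{\mathcal S}
\newcommand{\sC}{\mathsf C}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fg}{\mathfrak g}
\newcommand{\av}[1]{\langle #1\rangle}
\allowdisplaybreaks

\title{Convergence and Euclidean invariance of the smooth cut-off approximations of the $\Phi^4$-measure on $\R^3$ at every coupling}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
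Albeverio and Kusuoka obtained $\Phi^4_3$-measures on $\R^3$ as subsequential limits of measures $\mu_{M,N}$ whose interaction is cut off smoothly at distance $M$ and at momentum $2^N$, assuming $M=2^{o(N)}$. They left uniqueness and translation invariance of the limit open. We prove both, for every coupling constant and every mass, including the critical point and the two-phase region. The whole family converges as $M,N\to\infty$ with $M\le 2^{\theta N}$, for any $\theta<1/6$. The limit is independent of the cut-off functions and is also the limit of periodic lattice measures. It is the average of two Euclidean invariant, reflection positive and mixing measures, which may coincide. The proof combines a quantitative comparison between momentum and lattice cut-offs with a differential inequality for the lattice model which is uniform in the mesh.
\end{abstract}

{\bf AMS Classification Numbers:} 81T08, 81S20, 60H15, 82B20

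\section{Introduction}

\subsection{Background}

A construction of the $\Phi^4_3$-measure starts from a model with an ultraviolet and a volume cut-off. Uniform bounds give limit points. It is a separate problem to show that there is only one, and that it has the symmetries broken by the cut-offs.

After the stability estimate of Glimm and Jaffe \cite{GJ73}, this problem was solved at weak coupling by cluster expansions \cite{FO,MS}. Euclidean invariant states at arbitrary coupling can be selected by an external field and correlation inequalities \cite{FO2}; see also \cite{Pa} for the lattice approximation and \cite{BFS} for a construction by skeleton inequalities. The model has a phase transition \cite{FSS}, so the existence of such states does not identify the limit of a given approximation at zero field.

The theories of singular stochastic partial differential equations \cite{Ha,GIP} led to new constructions at every coupling. Gubinelli and Hofmanov\'a \cite{GH} obtained translation invariant limit points of periodic lattice measures. Albeverio and Kusuoka \cite{AK} obtained rotation invariant limit points, with associated stationary flows, from smooth cut-offs. They conjectured translation invariance at least for small coupling, and asked whether their measures agree with those of \cite{GH}. Translation invariance also remains open in their recent paper on two dimensions \cite{AK2}, which moreover points out a gap in the proof of reflection positivity in \cite{AK}.

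Duch, Hairer, Yi and Zhao \cite{DHYZ} proved uniqueness of the invariant measure of the infinite volume dynamics, and the Osterwalder--Schrader axioms, at small coupling. Peroni and Weber \cite{PW} extended this, together with convergence of the lattice measures, to all masses above the critical one defined by the susceptibility. To our knowledge these are the strongest results on the problem. They cover neither the critical point nor the two-phase region, and they do not treat the approximations of \cite{AK}.

In the present paper we identify the limit of these approximations for all values of the parameters. There are two obstacles. First, the momentum cut-off destroys the correlation inequalities. We restore them by comparing with a lattice model, using a Gaussian interpolation as in \cite{Po} and the first step of the variational method of Barashkov and Gubinelli \cite{BG}. Second, the shell in which the interaction is switched off acts as a boundary condition which is not monotone in $M$. We therefore have to show that free and plus boundary conditions give the same even moments in the continuum limit. On a fixed lattice this is known for the Ising model \cite{Le,Bo,ADS,Ra} and for the $\vp^4$-model \cite{GPPS}, but those results are not uniform in the mesh.

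For the second step we combine the Lee--Yang theorem with the differential inequality which Aizenman, Barsky and Fern\'andez \cite{ABF} derive from the GHS inequality, and with an inequality in the reverse direction (Proposition \ref{prop:reverse}). The latter is related to the inequalities of Aizenman and Graham \cite{AG} and to the reversed Simon--Lieb inequality of \cite{DP}. Its proof uses the random walk representation \cite{BFSp} and, as in \cite{Ai,GPPS}, random currents for the Simon--Griffiths approximation \cite{SG}.

\subsection{Setting and main theorems}

Let $\psi,\rho$ be non-negative smooth functions on $\R^3$ which equal $1$ for $|x|\le1$ and vanish for $|x|\ge2$, with $\psi$ even. Put $\psi_N=\psi(2^{-N}\cdot)$ and $\rho_M=\rho(\cdot/M)$, and let $P_N$ be the Fourier multiplier $\psi_N$. Fix $\lambda,m_0>0$ and $r\in\R$. Let $\mu_0$ be the centered Gaussian measure with covariance $[2(m_0^2-\triangle)]^{-1}$, and let $Z$ be the stationary solution of $\partial_tZ=(\triangle-m_0^2)Z+\dot W$, where $\dot W$ is space-time white noise. The counterterms are $C_1^{(N)}=E[(P_NZ_0)(0)^2]$ and
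\begin{equation}\label{eq:C2}
C_2^{(M,N)}(x)=E\Big[\Big(\mathcal Z_0\odot\int_0^\infty e^{t(\triangle-m_0^2)}P_N^2\mathcal Z_{-t}\,dt\Big)(x)\Big],\qquad
\mathcal Z_t=\rho_M^2\big((P_NZ_t)^2-C_1^{(N)}\big).
\end{equation}
Here $f\odot f'=\sum_{|i-j|\le1}\Delta_if\,\Delta_jf'$ is the resonant product of the Littlewood--Paley theory. Define
\begin{align*}
U_{M,N}(\phi)&=\int\rho_M^4\Big\{\frac\lambda4(P_N\phi)^4+\frac12\big(r-3\lambda C_1^{(N)}+9\lambda^2C_2^{(M,N)}\big)(P_N\phi)^2\Big\}dx,\\
\mu_{M,N}(d\phi)&=Z_{M,N}^{-1}\exp(-2U_{M,N}(\phi))\,\mu_0(d\phi).
\end{align*}

\begin{rem}\rm
The case $r=0$ is that of \cite{AK}; the parameter $r$ gives access to all phases. We fix two conventions. The density is printed in \cite{AK} as $e^{-U_{M,N}}$, but with the above normalization of $\mu_0$ and $\dot W$ the invariant measure of their equation has density $e^{-2U_{M,N}}$. Also, $C_2^{(M,N)}$ appears there both as a closed formula and as the expectation \eqref{eq:C2}. We use only the expectation, on which their renormalization rests.
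\end{rem}

\begin{thm}\label{thm:main}
For all $\lambda,m_0>0$ and $r\in\R$ there is a probability measure $\mu$ on $\cS'(\R^3)$, independent of $\psi$ and $\rho$, with the following property. Let $\theta<1/6$ and $f\in C_0^\infty(\R^3)$. As $M,N\to\infty$ with $M\le2^{\theta N}$, the law and all moments of $\av{f,\phi}$ under $\mu_{M,N}$ converge to those under $\mu$.
\end{thm}

Theorem 1.1 of \cite{AK} gives convergence along a subsequence when $M_N2^{-\delta N}\to0$ for all $\delta>0$. By the tightness proved there and Theorem \ref{thm:main}, the whole sequence $\mu_{M_N,N}$ converges in the weighted Besov spaces of \cite{AK}, and every flow constructed there has stationary law $\mu$. In particular, for $r=0$ their results on non-Gaussianity and on the support apply to $\mu$.

\begin{thm}\label{thm:prop}
We have $\mu=\frac12(\mu^++\mu^-)$, where $\mu^-$ is the image of $\mu^+$ under $\phi\mapsto-\phi$, and the following hold.
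\begin{enumerate}
\item $\mu^\pm$ and $\mu$ are invariant under all translations, rotations and reflections of $\R^3$.
\item $\mu^\pm$ and $\mu$ are reflection positive, and their Laplace transforms are at most $\exp\{C(\|f\|_1+\|f\|_2^2)\}$.
\item $\mu^\pm$ are mixing under translations.
\item Consider the lattice measure \eqref{eq:lattice} with $g=\lambda/2$, zero field and dyadic mesh $\e$ on a torus of side $L$. If $\e\to0$ and $L/|\log\e|\to\infty$, then the law and the moments of $\vp(f)/\sqrt2$ converge to those of $\av{f,\phi}$ under $\mu$, for all $f\in C_0^\infty(\R^3)$.
\end{enumerate}
\end{thm}

We do not remove the polynomial restriction on $M$, and we do not prove convergence of the whole sequence of flows on path space.

In Section \ref{sec:UV} we compare the two regularizations. Section \ref{sec:corr} contains correlation inequalities, and Section \ref{sec:field} treats a positive external field. In Section \ref{sec:conv} we remove the field and prove Theorem \ref{thm:main}. Theorem \ref{thm:prop} is proved in Section \ref{sec:prop}. The counterterm \eqref{eq:C2} is estimated in the Appendix.

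\section{Comparison of momentum and lattice cut-offs}\label{sec:UV}

\subsection{Notation and statement}

Put $g=\lambda/2$, and let $\e=2^{-n}$. On $\e\mathbb Z^3$ the symbol $\int$ means $\e^3\sum$; kernels and norms refer to this measure, and $\vp(f)=\int\vp f$. We write $A=m_0^2-\triangle_\e$, with symbol $m_0^2+|p|_\e^2$.

Fix $K\ge1$. A \emph{datum of size} $M\ge1$ is a triple $(\varrho,\mathsf r,\mathsf h)$ of functions on $\R^3$ whose absolute values and Lipschitz constants are at most $K$, such that $\varrho\ge0$ is supported in $B=\{|x|\le3M\}$. Put $\chi=\varrho^4$. For a centered stationary Gaussian field $\vp$ with covariance $\sC$, on $\R^3$ or on the lattice, let $\vp^{:j:}$ be its Wick powers, and set
\[
V(\vp)=\int\chi\Big\{\frac g4\vp^{:4:}+\frac12\tilde r\vp^{:2:}-\mathsf h\vp\Big\},\qquad \tilde r=\mathsf r+6g^2b\chi,\qquad b=\int\sC^3 .
\]
Weighting by $e^{-V}$ and normalizing defines three measures:
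\begin{itemize}
\item $\nu_N$ on $\R^3$, for $\hat\sC=\psi_N^2/(m_0^2+|p|^2)$;
\item $\nu_N^\e$ on the lattice, for $\hat\sC=\psi_N^2/(m_0^2+|p|_\e^2)$ and $N\le n$;
\item $\nu^\e$ on the lattice, for $\sC=A^{-1}$.
\end{itemize}
For $f$ with the same bounds as $\mathsf h$, let $\cW_N(f)$, $\cW_N^\e(f)$, $\cW^\e(f)$ be the corresponding values of $\log\nu(e^{\vp(\chi f)})$. Constants may depend on $g,m_0,\psi,K$, but not on $M,N,\e$.

\begin{prop}\label{prop:UV}
The limit $\cW_\infty(f)=\lim_N\cW_N(f)$ exists. For every $\beta<1/2$ and some absolute constant $\delta\in(0,1)$,
\begin{align}
|\cW_N(f)-\cW_\infty(f)|&\le C_\beta M^32^{-\beta N}&&\text{if }M^4\le2^N,\label{eq:UV1}\\
|\cW^\e(f)-\cW_\infty(f)|&\le C\e^\delta&&\text{if }M\le\e^{-\delta}.\label{eq:UV2}
\end{align}
\end{prop}

We begin with a crude estimate. In it we regard each of the three measures as a measure on any Gaussian probability space carrying the field.

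\begin{lem}\label{lem:crude}
Let $L=CM^34^N$ for $\nu=\nu_N,\nu_N^\e$, and $L=CM^3\e^{-2}$ for $\nu=\nu^\e$. Every Gaussian polynomial $X$ of degree at most $d$ satisfies $\nu(|X|)\le eL^{d/2}E[X^2]^{1/2}$. Moreover, $|\cW_N(f)-\cW_N^\e(f)|\le C(M2^N)^{k_0}\e$ with an absolute constant $k_0\in\mathbb N$.
\end{lem}

\begin{proof}
Since $V\ge-L$ and $EV=0$, the density of $\nu$ is at most $e^L$. Thus $\nu(|X|)\le eE[|X|^L]^{1/L}$, and hypercontractivity gives the first claim.

Realize both fields by applying the square roots of their symbols to one white noise on $\R^3$. Their values at points at distance at most $2\e$ differ by at most $C4^N\e$ in $L^2(P)$. The two values of $\sC(0)$, and of $b$, differ by at most $C2^{CN}\e$. Hence the interactions satisfy $E[(V-V')^2]^{1/2}\le CM^32^{CN}\e$, with absolute exponents. By Jensen's inequality, $|\log Ee^{-V}-\log Ee^{-V'}|$ is at most $\nu_N(|V-V'|)+\nu_N^\e(|V-V'|)$. Apply this with $\mathsf h$ and with $\mathsf h+f$.
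\end{proof}

\subsection{Stochastic estimates}

We now work on the lattice. Put $\vartheta_j=\psi_j^2$ for $j\le n$, and $\vartheta_{n+1}=1$. Fix $N\le n$ and $s\in[0,1]$, and let
\[
\ell=2^{-N},\qquad\vartheta=(1-s)\vartheta_N+s\vartheta_{N+1},\qquad\sC=\vartheta A^{-1},\qquad\Gamma=\partial_s\sC.
\]
Let $\nu$ be the weighted measure for this covariance. With a cylindrical Brownian motion $\mathsf B$, define
\[
J_t=(2t^{-3}\vartheta e^{-A/t^2})^{1/2},\quad W_t=\int_0^tJ_{t'}\,d\mathsf B_{t'},\quad W=W_\infty,\quad Y=-g\int_0^\infty J_t^2(\chi W_t^{:3:})\,dt.
\]
The covariance of $W_t$ is $\sC_t=\sC e^{-A/t^2}$, and $\sC_t(0)\le C\min(1+t,\ell^{-1})$.

Put $G_\ell(x)=(|x|+\ell)^{-1}(1+|x|)^{-4}$ and $G=G_\e\ge G_\ell$. The kernel of $\vartheta$ is bounded by $C_j\ell^{-3}(1+|x|/\ell)^{-j}$ for every $j$, and the heat kernel is positive. The symbol of $\Gamma$ is smooth and supported where $|p|$ is of order $1/\ell$. Therefore
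\begin{equation}\label{eq:kernels}
|\sC_t(x)|+\int_0^\infty|J_{t'}^2(x)|\,dt'\le CG_\ell(x),\qquad|\Gamma(x)|\le C_j\ell^{-1}(1+|x|/\ell)^{-j}.
\end{equation}
The Cauchy--Schwarz inequality in Fourier space gives
\begin{equation}\label{eq:CM}
\Big\|\int_0^\infty J_tv_t\,dt\Big\|_{H^1}^2\le C\int_0^\infty\|v_t\|_2^2\,dt.
\end{equation}

We write $X\lesssim X'$ if $X\le\Theta X'$ for a random variable $\Theta$ which satisfies $\|\Theta\|_{L^p(P)}\le C_{p,\alpha}(M/\e)^\alpha$ for all $p<\infty$ and $\alpha>0$. The same $\Theta$ must serve for all points and test functions occurring in the inequality. If $X(x)$ are Gaussian polynomials of bounded degree with $\|X(x)\|_{L^2(P)}\lesssim a$, then hypercontractivity and summation of high moments over $x$ give
\begin{equation}\label{eq:sup}
|X(x)|\lesssim a(1+\operatorname{dist}(x,B)).
\end{equation}
We have $|\tilde r|\lesssim1$ and $EY(x)^2\le C\|G\|_2^2\|G^3\|_1\lesssim1$. Using \eqref{eq:CM} and $\|J_t\|^2\le Ct^{-3}e^{-m_0^2/t^2}$ for the last bound, we get
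\begin{equation}\label{eq:WY}
\sup_B|W^{:j:}|\lesssim\ell^{-j/2},\qquad\sup_B|Y|\lesssim1,\qquad\|Y\|_{H^1}^2\lesssim\ell^{-1}M^3.
\end{equation}

\begin{lem}\label{lem:stoch}
Let $u$ range over functions supported in $B$.
\begin{enumerate}
\item If $X(x)$ are polynomials of bounded degree, $|EX(x)X(x')|\le\mathcal K(x-x')$ and $\int G\mathcal K\lesssim a^2$, then $|\int Xu|\lesssim a\|u\|_{W^{1,1}}$.
\item This holds with $a=1$ for $X=cW^{:i:}Y^j$, where $i\le2$, $i+j\le3$ and $c$ is a deterministic function with $|c|\lesssim1$.
\item $|\int Wu|\lesssim\|u\|_1^{1/2}\|u\|_{W^{1,1}}^{1/2}$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) With $F=A^{-1}X$ we have $\int Xu=\int(\nabla F\cdot\nabla u+m_0^2Fu)$. The kernels of $A^{-1}$ and $\nabla A^{-1}$ are bounded by $C(|x|+\e)^{-2}e^{-c|x|}$, whose convolution square is at most $CG$. Apply \eqref{eq:sup} to $F$ and $\nabla F$.

(ii) This is power counting as in \cite{We}. By Wick's theorem and \eqref{eq:kernels}, $\int G\mathcal K$ is bounded by finitely many integrals of $\prod_{e\in H}G(x_e)$ over all vertices but one. Here $H$ is a connected multigraph without loops, which includes the edge $G(x-x')$, and $x_e$ is the difference of the endpoints of $e$. All degrees are at most four, and no two vertices are joined by four edges. Hence any $k$ vertices span at most $3(k-1)$ edges.

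For fixed positions, let $T$ be a minimal spanning tree of the complete graph on the vertices. An edge of $H$ of length at most $t$ has both endpoints in one component of $\{e\in T:|x_e|\le t\}$. So $H$ has at most three times as many edges of length at most $t$ as $T$. Integrate this against $dt/(t+\e)$ on $(0,1)$. For the decaying factors use that $H$ contains a spanning tree and that $T$ is minimal. This gives
\[
\prod_{e\in H}G(x_e)\le C\prod_{e\in T}(|x_e|\wedge1+\e)^{-3}(1+|x_e|)^{-4}.
\]
Summation over trees and integration give a power of $|\log\e|$.

(iii) Split $W=(1-e^{-t^2A})W+e^{-t^2A}W$. A Fourier computation shows that for the first part $F$ and $\nabla F$ have variance at most $Ct$, and that the second part has variance at most $C/t$. Hence $|\int Wu|\lesssim t^{1/2}\|u\|_{W^{1,1}}+t^{-1/2}\|u\|_1$, simultaneously for the dyadic $t\in[\e,1]$. For $t<\e$ this follows from \eqref{eq:WY}. Optimize in $t$.
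\end{proof}

\subsection{An a priori bound}

For $\zeta\in H^1$ put $\cE=\cE(\zeta)=M^3+\|\zeta\|_{H^1}^2+\|\varrho\zeta\|_4^4$.

\begin{lem}\label{lem:apriori}
Let $F$ be a continuous function of $(\vp_x)_{\chi(x)>0}$ with at most linear growth. If $|F(W+Y+\zeta)|\lesssim M^{3/2}\cE^{1/2}$ for all $\zeta$, then $\log\nu(e^F)\lesssim M^3$.
\end{lem}

\begin{proof}
The function $V-F$ is bounded below and has polynomial growth. The Bou\'e--Dupuis formula \cite{BoDu,Us} states that
\[
-\log Ee^{-(V-F)(W)}=\inf_uE\Big[(V-F)\Big(W+\int_0^\infty J_tu_t\,dt\Big)+\frac12\int_0^\infty\|u_t\|_2^2\,dt\Big],
\]
where $u$ ranges over adapted processes of finite cost. As in \cite{BG}, put $v_t=u_t+gJ_t(\chi W_t^{:3:})$ and $\zeta=\int J_tv_t\,dt$, so that $\int J_tu_t\,dt=Y+\zeta$. Since $W_t^{:3:}$ is a martingale,
\[
E\Big[g\int\chi W^{:3:}(Y+\zeta)+\frac12\int\|u_t\|_2^2\,dt\Big]=\frac12E\int\|v_t\|_2^2\,dt+\text{const}.
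\]
Expanding the rest of $V$ in $\zeta$, the cost becomes
\[
c_0+E\Big[\sum_{j=1}^3\int a_j\chi\zeta^j+\frac g4\|\varrho\zeta\|_4^4+\frac12\int\|v_t\|_2^2\,dt-F(W+Y+\zeta)\Big],
\]
with $c_0$ independent of $u$ and $F$. Here $a_3=g(W+Y)$, while $a_1$ and $a_2$ are sums of the fields in Lemma \ref{lem:stoch}(ii). The choice $v=0$, $F=0$ gives $-\log Ee^{-V}\le c_0$.

By H\"older's inequality,
\begin{gather*}
\|\chi\zeta\|_{W^{1,1}}\le CM^{3/2}\cE^{1/2},\qquad\|\chi\zeta^3\|_{W^{1,1}}\le C\cE,\\
\|\chi\zeta^2\|_{W^{1,1}}+\|\chi\zeta^3\|_1\le CM^{3/4}\cE^{3/4}.
\end{gather*}
By Lemma \ref{lem:stoch}, the terms containing $a_j$ or $F$ are therefore $\lesssim M^{3/8}\cE^{7/8}$ in absolute value. By \eqref{eq:CM}, the two positive terms are at least $c(\cE-M^3)$. Young's inequality bounds the cost below by $c_0-CM^3E\Theta^8$, which proves the lemma.
\end{proof}

\subsection{Interpolation between consecutive cut-offs}

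Gaussian expectations satisfy $\partial_sE=\frac12E\triangle_\Gamma$, where $\triangle_\Gamma=\sum\Gamma(x-y)\partial_{\vp_x}\partial_{\vp_y}$, and $\partial_s+\frac12\triangle_\Gamma$ annihilates Wick powers. Thus $\partial_s\log Ee^{-V}=\nu(\Pi)$, where
\[
\Pi(\vp)=\frac12\av{\mathcal N,\Gamma\mathcal N}-3g^2\dot b\int\chi^2\vp^{:2:},\qquad\mathcal N=\chi(g\vp^{:3:}+\tilde r\vp-\mathsf h),\qquad\dot b=3\int\Gamma\sC^2.
\]

\begin{lem}\label{lem:Pi}
$|\Pi(W+Y+\zeta)-\Pi(W+Y)|\lesssim\ell^{1/2}\cE+\ell^2\cE^3$.
\end{lem}

\begin{proof}
Put $D=Y+\zeta$. By \eqref{eq:WY} and Sobolev's inequality,
\[
\|\varrho D\|_k^k\lesssim\cE\ \ (k\le4),\qquad\|\varrho D\|_5^5\lesssim\cE^2,\qquad\|\varrho D\|_6^6\lesssim\cE^3,\qquad\|\varrho D\|_{H^1}^2\lesssim\ell^{-1}\cE.
\]
Write $\Pi(W+D)=\sum_{k=0}^6\Pi_k(D)$ with $\Pi_k$ homogeneous of degree $k$. It suffices to bound $\Pi_1(\zeta)$, and $\Pi_k(D)$ for $k\ge2$.

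Since $\|\Gamma\|_1\le C\ell^2$, Young's inequality gives $|\Pi_k(D)|\lesssim\ell^{k/2-1}\|\varrho D\|_k^k$. This settles $k\ge3$. Terms containing $\tilde r$ or $\mathsf h$ gain another factor $\ell$, so we may omit them for $k=1,2$.

For $k=2$ we are left with
\[
3g^2\av{\chi WD^2,\Gamma(\chi W^{:3:})}+\tfrac92g^2\av{\chi DW^{:2:},\Gamma(\chi DW^{:2:})}-3g^2\dot b\|\chi D\|_2^2 .
\]
In the middle term replace $(\chi D)(x)(\chi D)(y)$ by $(\chi D)(x)^2$. By \eqref{eq:kernels} and \eqref{eq:sup}, the error is $\lesssim\ell\|\chi D\|_2\|\nabla(\chi D)\|_2\lesssim\ell^{1/2}\cE$. The result is $g^2\int X_2(\varrho D)^2$ with
\[
X_2=3\varrho^2W\,\Gamma(\chi W^{:3:})+\varrho^6\big(\tfrac92W^{:2:}\,\Gamma W^{:2:}-3\dot b\big).
\]
This field is even, and it is centered because $\dot b=3\int\Gamma\sC^2$. So in $EX_2(x)X_2(x')$ at least two of the four contractions join the two factors. Bound two such contractions by
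\[
G_\ell(y-y')\le C(1+|x-y|/\ell)^5(1+|x'-y'|/\ell)^5G(x-x')
\]
and the others by $C/\ell$. The two kernels $\Gamma$ contribute $C\ell^4$, so the covariance is at most $C\ell^2G(x-x')^2$. Lemma \ref{lem:stoch}(i) gives $|\int X_2(\varrho D)^2|\lesssim\ell\|(\varrho D)^2\|_{W^{1,1}}\lesssim\ell^{1/2}\cE$.

For $k=1$ we are left with $g^2\int X_1\chi\zeta$, where $X_1=3W^{:2:}\Gamma(\chi W^{:3:})-6\dot b\chi W$. For its components in the third and fifth chaos, at least three of the five contractions join the two factors. Their covariance is thus at most $C\ell G^2$, and they contribute $\lesssim\ell^{1/2}\cE$. The component in the first chaos is $18\mathcal D(\chi W)$, where
\[
\mathcal Du(x)=\int\Gamma(y)\sC(y)^2\big(u(x-y)-u(x)\big)dy.
\]
The operator $\mathcal D$ is symmetric and $\|\mathcal Du\|_2\le C\ell\|\nabla u\|_2$. So this component contributes at most $C\ell\|\chi W\|_2\|\nabla(\chi\zeta)\|_2\lesssim\ell^{1/2}\cE$.
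\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:UV}]
Let $M^4\le1/\ell$. The bound in Lemma \ref{lem:Pi} is then at most $2\ell^{1/2}M^3(\cE/M^3)^3$.

We first show that $\Pi(W+Y)$ is concentrated. Shift $\mathsf B$ in a Cameron--Martin direction $v$ of norm one, and put $\zeta_t=\int_0^tJv$. The derivative of $W+Y$ is
\[
\zeta'=\zeta_\infty-3g\int_0^\infty J_t^2(\chi W_t^{:2:}\zeta_t)\,dt.
\]
By \eqref{eq:CM}, uniformly in $v$,
\[
\|\zeta'\|_{H^1}^2\le C+C\int_0^\infty\|J_t\|^2\sup_B|W_t^{:2:}|^2dt\lesssim1.
\]
The derivative at zero of the polynomial $t\mapsto\Pi(W+Y+t\zeta')-\Pi(W+Y)$ is bounded by a constant times its supremum on $[-1,1]$. By Lemma \ref{lem:Pi} it is $\lesssim\ell^{1/2}M^3$. The Gaussian Poincar\'e inequality and hypercontractivity give $|\Pi(W+Y)-E\Pi(W+Y)|\lesssim\ell^{1/2}M^3$.

The terms of $\Pi(W+Y)$ containing $\mathsf h$ are $\lesssim\ell^{1/2}M^3$ by \eqref{eq:WY}. Hence there is a number $c_1$, \emph{independent of} $\mathsf h$, such that
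\[
|\Pi(W+Y+\zeta)-c_1|\lesssim\ell^{1/2}M^3(\cE/M^3)^3 .
\]
Lemma \ref{lem:apriori} applies to $F=M^3(\ell^{-1/2}M^{-3}|\Pi-c_1|)^{1/6}$. By Jensen's inequality, $\nu(F^6)\le(5+\log\nu(e^F))^6\lesssim M^{18}$. This means $\nu(|\Pi-c_1|)\lesssim\ell^{1/2}M^3$.

Apply this with $\mathsf h$ and $\mathsf h+f$, so that $c_1$ cancels. Integrate over $s$, and sum over the scales $N,\dots,n$. With Lemma \ref{lem:crude} we obtain
\[
|\cW_N(f)-\cW^\e(f)|\le C(M2^N)^{k_0}\e+C_\alpha(M/\e)^\alpha M^32^{-N/2}.
\]
Put $k=2k_0+2$. For $kN\le n\le k(N+1)$ the right-hand side is at most $C_\beta M^32^{-\beta N}$. The choice $n=k(N+1)$ serves both $N$ and $N+1$, so $\cW_N(f)$ is a Cauchy sequence and \eqref{eq:UV1} holds. Taking $N=\lfloor n/k\rfloor$ and $\delta=1/(16k)$ gives \eqref{eq:UV2}.
\end{proof}

\section{Correlation inequalities on the lattice}\label{sec:corr}

Let $\sC_m=(m^2-\triangle_\e)^{-1}$ and $a_\e(m)=m^2-3g\sC_m(0)+6g^2\int\sC_m^3$. For a finite set $Q\subset\e\mathbb Z^3$ and functions $r$ and $h\ge0$ on $Q$, let $\av\cdot_{r,h}=\av\cdot^Q_{r,h}$ be the probability measure with density proportional to
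\begin{equation}\label{eq:lattice}
\exp\Big(-\int_Q\Big\{\frac12\vp(-\triangle_\e\vp)+\frac g4\vp^4+\frac12(a_\e(m_0)+r)\vp^2-h\vp\Big\}\Big),
\end{equation}
where $\vp=0$ outside $Q$. The periodic measure is defined by the same formula on a torus. Where $\varrho=1$, the measure $\nu^\e$ has exactly these coefficients. We write $\av{F;F'}$ for covariances and $Q_R=[-R,R]^3\cap\e\mathbb Z^3$.

We use the following classical facts; see \cite{SG,GJ}.
\begin{itemize}
\item (Griffiths) Moments are non-negative. They increase with $h$, with $Q$ and with the couplings, and decrease with $r$. They also increase when boundary values are replaced by their absolute values.
\item (FKG) Increasing functions are positively correlated, and the measure increases stochastically with $h$.
\item (GHS) Third cumulants of $\vp$ are non-positive. Thus $\av{\vp_x;\vp_y}$ decreases with $h$, and $\av{\vp_x;\vp_y^2}\le2\av{\vp_y}\av{\vp_x;\vp_y}$.
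\item (Lee--Yang) For constant $h$, the function $h\mapsto\int_Q\av{\vp_x}_{r,h}$ extends holomorphically to $\operatorname{Re}h>0$, with non-negative real part.
\end{itemize}
We also use a consequence of Vitali's theorem. If random variables have non-negative moments and their Laplace transforms converge on $[0,\infty)$, then their laws and moments converge.

\subsection{Large mass}

\begin{lem}\label{lem:mass}
For every sufficiently large $m$ there is $\kappa\ge1$ such that, for small $\e$, there is a function $S_*\ge0$ with
\[
\int S_*(x)e^{cm|x|}dx\le Cm^{-2},\qquad|S_*-\sC_m|\le Cm,\qquad\|S_*\|_2^2\le C/m,
\]
and $\av{\vp_x\vp_y}^Q_{r+\kappa,0}\le S_*(x-y)$ for all $Q$ and $r\ge-K$. The constants $c,C$ do not depend on $m$. Any infinite volume limit of periodic two-point functions with $r\le K$ and $h\ge0$ is at least $S_*$.
\end{lem}

\begin{proof}
Let $S$ be the two-point function on a large torus, at zero field and with quadratic coefficient $a_\e(m)$ computed on that torus. By scaling we may take $m=1$ and $g$ small. Write $\sC=\sC_1$. Brydges, Fr\"ohlich and Sokal \cite{BFS} (see \cite[Section 4]{BD} for finite tori) prove, uniformly in mesh and volume, that $\|S-\sC\|_1+\|S-\sC\|_\infty\le1$ and $S\le\sC+\sC*\Sigma*S$, where
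\[
\Sigma=-3g(S(0)-\sC(0))\delta_0+6g^2(S^3-\sC^3)+6g^2\Big(\sC^3-\delta_0\int\sC^3\Big).
\]
Put $\|F\|_{(t)}=\int|F|e^{t|x|}$ for small $t\ge0$. We have $|S^3-\sC^3|\le C(\sC^2+\sC+S)$ and $\|\sC(\cdot-y)-\sC\|_{(t)}\le C|y|e^{t|y|}$. Thus $X(t)=\|S\|_{(t)}$ satisfies $X\le C+Cg(1+X)X$. Since $X$ is continuous and $X(0)\le2$, it stays bounded on an interval $[0,c]$.

Undo the scaling, and let $S_*$ be a limit point as the torus grows. The first two bounds hold and imply the third. As $\e\to0$, the difference $a_\e(m)-a_\e(m_0)$ has a finite limit, which tends to infinity with $m$. The comparisons follow from Griffiths' inequalities.
\end{proof}

\subsection{Random walks}

Let $\mathbb P_{xy}$ be the measure on continuous-time paths $\omega$ from $x$ to $y$ in $Q$ which represents $\int_0^\infty e^{t\triangle_{\e}}(x,y)dt$ with Dirichlet conditions. Let $|\omega|$ be the duration and $\tau$ the occupation density, so that $\int\tau=|\omega|$. Put
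\[
z_{r,h}(\omega)=e^{-\int(g\tau^2+(a_\e(m_0)+r)\tau)}\av{e^{-g\int\tau\vp^2}}_{r,h},\qquad
\cG^\kappa_{r,h}(x,y)=\int\mathbb P_{xy}(d\omega)\,z_{r,h}(\omega)e^{-\kappa|\omega|}.
\]
The representation of \cite{BFSp} reads, with $\partial_y=\e^{-3}\partial/\partial\vp_y$,
\[
\av{\vp_xF}_{r,h}=\int dy\int\mathbb P_{xy}(d\omega)\,z_{r,h}(\omega)\av{\partial_yF+h_yF}_{r+2g\tau,h}.
\]
Taking $F=1$ and $F=\vp_y$ gives
\begin{equation}\label{eq:rw}
\av{\vp_x}=\int\cG^0(x,y)h_y\,dy,\qquad\av{\vp_x;\vp_y}\le\cG^0(x,y)\le\av{\vp_x\vp_y}.
\end{equation}
For concatenated paths, and for $q\ge0$ and $0\le h'\le h$, we have
\begin{equation}\label{eq:z}
z_{r,h}(\omega_1\circ\omega_2)=z_{r,h}(\omega_2)z_{r+2g\tau_2,h}(\omega_1),\qquad z_{r+q,h'}(\omega)\ge e^{-\int q\tau}z_{r,h}(\omega).
\end{equation}
The identity follows from the definition, and also holds with the two paths exchanged. The inequality follows from Griffiths' inequalities, because $\log\av{e^{-g\int\tau\vp^2}}_{r,h}=-g\int_0^1\int\tau\av{\vp^2}_{r+2sg\tau,h}\,ds$.

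In particular $\cG^\kappa_{r,h}(x,y)\le S_*(x-y)$ for $r\ge-K$ and $\kappa$ as in Lemma \ref{lem:mass}. Cutting a path at a visit to $v$ gives
\begin{equation}\label{eq:cut}
\int\mathbb P_{xy}(d\omega)\,z_{r,h}(\omega)e^{-\kappa|\omega|}\tau(v)\le\cG^\kappa_{r,h}(x,v)\sup_{q\ge0}\cG^\kappa_{r+q,h}(v,y)
\end{equation}
for any $\kappa\ge0$, and the same bound with $x$ and $y$ exchanged.

\subsection{Random currents}

\begin{lem}\label{lem:currents}
Fix $Q,r,h$ and put $\Phi=\int_Q\vp$. There are finite measures $\pi_x$ on $[0,\infty)^Q$, $x\in Q$, such that $T(x,y)=\int\pi_x(dq)\av{\vp_y}_{r+q,h}$ satisfies
\begin{align}
\av{\vp_x\vp_y;\Phi}&=T(x,y)+T(y,x),\label{eq:T1}\\
\int\pi_x(dq)\,q_v\av{\vp_y}_{r+q,h}&\le3g\av{\vp_x\vp_v}T(v,y).\label{eq:T2}
\end{align}
Moreover, for $f\ge0$ and $j\ge1$,
\begin{equation}\label{eq:T3}
\av{\vp(f)^{2j};\Phi}\le C_j\av{\vp(f)^{2j-2}}\av{\vp(f)^2;\Phi}.
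\end{equation}
\end{lem}

\begin{proof}
\emph{Step 1: Ising spins.} Consider a finite Ising ferromagnet whose field is represented by a ghost vertex $\fg$, and fix a vertex $o$. For a list $I$ of vertices, let $\mathbf M^I$ be the product weight of two currents with sources $I$ (modulo two) and $\emptyset$, divided by the square of the partition function; see \cite{Ai}. Let $\cS$ and $\cS'$ be the clusters of $o$ and $\fg$ in the sum of the currents. For lists $I,I'$ of odd length put
\[
T(I,I')=\mathbf M^{I,I',o,\fg}[\fg\notin\cS,\ I\subset\cS,\ I'\cap\cS=\emptyset].
\]
By the switching lemma, $\av{\sigma_{x_1}\cdots\sigma_{x_{2j}};\sigma_o}=\mathbf M^{x_1,\dots,x_{2j},o,\fg}[\fg\notin\cS]$. Every cluster contains an even number of sources. So this is the sum of $T(I,I')$ over the splittings of $(x_1,\dots,x_{2j})$ into two odd lists. For $j=1$ this is \eqref{eq:T1}.

Conditioning on either cluster gives
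\[
T(x,y)=\mathbf M^{x,o}\big[1_{\fg\notin\cS}\av{\sigma_y}_{\cS^c}\big]=\mathbf M^{y,\fg}\big[\av{\sigma_x\sigma_o}_{\cS'^c}\big].
\]
Here the subscript denotes the model with the cluster deleted, and deleted spins are zero. Switching in $\cS'^c$ and Griffiths' inequality give
\begin{equation}\label{eq:tree}
\mathbf M^{x,o}\big[1_{\fg\notin\cS,\,v\in\cS}\av{\sigma_y}_{\cS^c}\big]=\mathbf M^{y,\fg}\big[\av{\sigma_x\sigma_v}_{\cS'^c}\av{\sigma_v\sigma_o}_{\cS'^c}\big]\le\av{\sigma_x\sigma_v}T(v,y).
\end{equation}
In the same way,
\begin{equation}\label{eq:tight}
\mathbf M^{x,o}[\fg\notin\cS]=\av{\sigma_x;\sigma_o},\qquad\mathbf M^{x,o}[\fg\notin\cS,\ v\in\cS]\le\av{\sigma_x\sigma_v}\av{\sigma_v;\sigma_o}.
\end{equation}

Newman's inequality \cite{Ne} states that $\av{\sigma_w\sigma_I}\le\sum_{x\in I}\av{\sigma_w\sigma_x}\av{\sigma_{I\setminus x}}$ at zero field. Apply it first in $\cS^c$, with $w=\fg$ and the list $I'$. Then relax $I\subset\cS$ to $I\cap\cS'=\emptyset$, and apply it in $\cS'^c$ with $w=o$. With Griffiths' inequalities we obtain
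\[
T(I,I')\le\sum_{x\in I,\,y\in I'}\av{\sigma_{I\setminus x}\sigma_{I'\setminus y}}T(x,y).
\]
This gives \eqref{eq:T3} for non-negative combinations of Ising spins.

\emph{Step 2: the limit.} Let $c_*=(3g\e^3)^{-1/4}$. Replace each site $x$ by a block of $k$ spins, and put $\vp_x=c_*k^{-3/4}\sum_i\sigma_{x,i}$. Use the weight $\exp\{(\sum_i\sigma_{x,i})^2/2k\}$ in place of $e^{-\e^3g\vp_x^4/4}d\vp_x$, and keep the other terms of \eqref{eq:lattice}. For large $k$ this is a ferromagnet, whose moments converge to those of $\av\cdot_{r,h}$ by \cite{SG}. This proves \eqref{eq:T3}.

Suppose $d=\e^3c_*^2\sqrt k\,q_v$ spins are deleted from the block $v$. Since $\frac1{2k}=\frac1{2(k-d)}-\frac d{2k(k-d)}$, the limit is then $\av\cdot_{r+q,h}$, uniformly for bounded $q$. Accordingly, associate to $\cS$ the vector $q_v=|\cS\cap\text{block }v|/(\e^3c_*^2\sqrt k)$. Let $\pi_x^k$ be the image of $\mathbf M^{(x,i),o}[\,\cdot\,;\fg\notin\cS]$, summed over $i$ and $o$ with the coefficients of $\vp_x$ and $\Phi$.

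Sum \eqref{eq:tree} and \eqref{eq:tight} over the block $v$. The spins of a block are exchangeable, so each of the two factors $\sigma_v$ may be replaced by $\vp_v/(c_*k^{1/4})$. The resulting constant is
\[
\frac{k}{\e^3c_*^2\sqrt k}\cdot\frac1{c_*^2\sqrt k}=3g.
\]
By \eqref{eq:tight}, the measures $\pi_x^k$ have bounded masses and first moments, so they converge along a subsequence. The magnetizations of the depleted models are bounded by those of the full model. Hence \eqref{eq:T1} passes to the limit, and \eqref{eq:T2} follows from \eqref{eq:tree} by Fatou's lemma.
\end{proof}

\section{The model with a positive external field}\label{sec:field}

In this section $r\in[-K,K]$ and $h\in(0,1]$ are constants, $\e$ is small, and $0\le f\in C_0^\infty(\R^3)$. Constants may also depend on $f$.

On a torus, integration by parts gives $g\av{\vp_x^4}+(a_\e(m_0)+r)\av{\vp_x^2}-h\av{\vp_x}\le\e^{-3}$. Hence $\av{\vp_x^2}\le C\e^{-3/2}$, and by Griffiths' inequalities this holds for every $Q$ and all bounded fields. The measures $\av\cdot^Q_{r,h}$ therefore increase to a translation invariant state $\nu^\e_{r,h}$. Put
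\[
\fm_\e(r,h)=\nu^\e_{r,h}(\vp_0),\qquad\gamma=\frac h{2+2\fm_\e(r,h)}.
\]

\begin{lem}\label{lem:decouple}
Let $h\ge\e$ and let $Q$ be a cube. Let $\nu$ be $\nu^\e_{r,h}$, or the periodic measure with parameters $r,h$ on a larger torus, or $\nu^\e$ for a datum of size at most $\e^{-2}$ which has $\mathsf h\ge0$ and equals $(1,r,h)$ on $Q$. If $x$, $y$ and the support of $f$ are at distance at least $d$ from $Q^c$, then with $\eta=C\e^{-C}e^{-c\gamma d}$,
\begin{gather*}
0\le\nu(\vp_x)-\av{\vp_x}^Q_{r,h}\le\eta,\qquad\nu(\vp_x;\vp_y)\le\av{\vp_x;\vp_y}^Q_{r,h}+\eta,\\
0\le\log\nu(e^{\vp(f)})-\log\av{e^{\vp(f)}}^Q_{r,h}\le\eta.
\end{gather*}
\end{lem}

\begin{proof}
By \eqref{eq:rw}, $\int\cG^0_{r+q,h}(x,y)dy\le\fm_\e/h$ for all $q\ge0$. Cut a path into $j+1$ pieces and integrate the last piece first, using \eqref{eq:z}. This gives
\[
\int dy\int\mathbb P_{xy}(d\omega)\,z_{r,h}(\omega)\frac{|\omega|^j}{j!}\le(\fm_\e/h)^{j+1},
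\]
and hence $\cG^{-\gamma}\le\e^{-3}/\gamma$. Fix one $m$ in Lemma \ref{lem:mass}. Then $\cG^\kappa\le C\e^{-3}e^{-c|x-y|}$, and by H\"older's inequality, for all $x,y\in Q$,
\[
\av{\vp_x;\vp_y}^Q_{r,h}\le\cG^0\le(\cG^{-\gamma})^{\kappa/(\kappa+\gamma)}(\cG^\kappa)^{\gamma/(\kappa+\gamma)}\le C\e^{-C}e^{-c\gamma|x-y|}.
\]
Condition $\nu$ on the field outside $Q$, and replace the boundary values by their absolute values. They act as an additional field $H\ge0$ on the boundary layer of $Q$. We have $\nu(H_w^2)\le C\e^{-C}$, by the bound above or by Lemma \ref{lem:crude}. By GHS,
\[
0\le\av{\vp_x}_{r,h+H}-\av{\vp_x}_{r,h}\le\int\av{\vp_x;\vp_w}_{r,h}H_w\,dw,\qquad\av{\vp_x;\vp_y}_{r,h+H}\le\av{\vp_x;\vp_y}_{r,h}.
\]
Averaging over $H$ and using Griffiths' inequalities proves the first two claims. By GHS the first claim also holds after both measures are tilted by $e^{s\vp(f)}$. Integration against $f$ and over $s\in[0,1]$ gives the third.
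\end{proof}

\begin{prop}\label{prop:field}
There is $\bar\fm<\infty$ such that $\fm_\e(r,h)\le\bar\fm$. As $\e\to0$, the law and the moments of $\vp(f)$ under $\nu^\e_{r,h}$ converge to those under a measure $\nu_{r,h}$ on $\cS'(\R^3)$. These moments are continuous in $r$, and
\begin{equation}\label{eq:Laplace}
\log\nu_{r,h}(e^{\vp(u)})\le\bar\fm(\|u\|_1+\|u\|_2^2),\qquad u\in\cS(\R^3).
\end{equation}
\end{prop}

\begin{proof}
Take $M=\e^{-2}$ and the datum $(\rho_M,-K,1)$. Lemma \ref{lem:apriori} with $F=\vp(\chi)$ and Jensen's inequality give $\nu^\e(\vp(\chi))\lesssim M^3$. Since $\gamma\ge c\e$, Lemma \ref{lem:decouple} gives $\nu^\e(\vp_x)\ge\fm_\e(-K,1)-1$ on $Q_{M/4}$, and $\nu^\e(\vp_x)\ge0$ everywhere. Hence $\fm_\e(r,h)\le C_\alpha\e^{-\alpha}$ for every $\alpha>0$.

Now take $M=\e^{-\delta}$ and the datum $(\rho_M,r,h)$. By the bound just proved, $\gamma M\ge c_h\e^{-\delta/2}$. Apply Lemma \ref{lem:decouple} and \eqref{eq:UV2} to this datum at the meshes $\e$ and $\e/2$:
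\[
|\log\nu^\e_{r,h}(e^{\vp(f)})-\log\nu^{\e/2}_{r,h}(e^{\vp(f)})|\le C_h\e^\delta.
\]
So the Laplace transforms converge, uniformly in $r$, and Jensen's inequality bounds $\fm_\e(-K,1)$. For fixed $\e$ they are continuous in $r$, being uniform limits of finite volume quantities by Lemma \ref{lem:decouple}.

By \eqref{eq:rw}, $\int\nu^\e_{r,1}(\vp_0;\vp_x)dx\le\bar\fm$. By Griffiths' inequalities we may replace $u$ by $|u|$ and $h$ by $1$, and GHS then gives \eqref{eq:Laplace} on the lattice. Polarization extends the convergence to signed test functions, and Minlos' theorem gives $\nu_{r,h}$.
\end{proof}

Let $\fm(r,h)$ be the mean of $\nu_{r,h}$. By monotonicity, $\nu_r^+=\lim_{h\downarrow0}\nu_{r,h}$ and $\fm_*(r)=\lim_{h\downarrow0}\fm(r,h)$ exist.

\begin{prop}\label{prop:LY}
Let $|r|<K$ and $w>0$. As $t\downarrow0$, the moments of $\nu_{r-t,t}$ and of $\nu_{r+2t,wt}$ converge to those of $\nu_r^+$.
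\end{prop}

\begin{proof}
For $t\le h$, the moments of $\vp(f)$ under $\nu_{r-t,t}$ lie between those under $\nu_r^+$ and $\nu_{r-t,h}$. Let $t\to0$ and then $h\to0$ to get the first claim.

As in \cite{ABF}, GHS gives $-\partial_r\av{\vp_x}\le\bar\fm\,\partial_h\av{\vp_x}$. Hence for $w>2\bar\fm$ and small $t$,
\[
\fm(r,(w-2\bar\fm)t)\le\fm(r+2t,wt)\le\fm(r,wt).
\]
Thus $\fm(r+2t,wt)\to\fm_*(r)$ for these $w$. By the Lee--Yang theorem and passage to the limit, $w\mapsto\fm(r+2t,wt)$ extends holomorphically to the right half-plane with non-negative real part. Such functions form a normal family. By Vitali's theorem, $\fm(r+2t,wt)\to\fm_*(r)$ for \emph{every} $w>0$.

For $h\ge wt$, the FKG inequality gives a monotone coupling of $\vp(f)$ under $\nu_{r+2t,h}$ and $\nu_{r+2t,wt}$. By \eqref{eq:Laplace} and the Cauchy--Schwarz inequality, their $j$th moments differ by at most $C_j(\fm(r+2t,h)-\fm(r+2t,wt))^{1/2}$. Again let $t\to0$ and then $h\to0$.
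\end{proof}

\begin{lem}\label{lem:two}
Put $S(x)=\nu^\e_{-K,1}(\vp_0\vp_x)$ and $S^T=S-\fm_\e(-K,1)^2$. Then $\|S^T\|_1+\|S^T\|_2\le C$. For every $L$ there is $c_L>0$ such that $S^T(x)\ge c_L$ for $|x|\le L$ and small $\e$.
\end{lem}

\begin{proof}
We have seen that $\|S^T\|_1\le\bar\fm$. By Lemma \ref{lem:decouple}, $\nu^\e_{r,h}$ is the limit of the periodic measures. So it satisfies the infrared bound \cite{FSS}:
\begin{equation}\label{eq:IR}
0\le\int\nu^\e_{r,h}(\vp_0;\vp_x)e^{ip\cdot x}dx\le|p|_\e^{-2}.
\end{equation}
Together these bound $\|S^T\|_2$.

By Lemma \ref{lem:mass}, $S^T\ge\sC_m-Cm-\bar\fm^2$. Hence $S^T(t_0e_1)\ge1$ for some dyadic $t_0>0$ and all small $\e$. The Messager--Miracle-Sol\'e inequality \cite{MMS,He} states that $S^T(x)\ge S^T(te_1)$ for $t\ge|x|_1$. With the $L^1$ bound it gives $S^T(t_0e_1/2)\le C$. By reflection positivity in sites and bonds, $j\mapsto S^T(j\e e_1)$ is log-convex. Thus $S^T(te_1)\ge e^{-Ct}$ for $t\ge t_0$, and the Messager--Miracle-Sol\'e inequality gives the claim.
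\end{proof}

\section{Convergence of $\{\mu_{M,N}\}$}\label{sec:conv}

Fix $0\le f\in C_0^\infty(\R^3)$ and $j\ge1$. For $R\in\e\mathbb N$, $Q=Q_{2R}$ and $f_a=f(\cdot-a)$ put
\[
\mathcal A(r,h)=\frac1{|Q_R|}\int_{Q_R}\av{\vp(f_a)^{2j}}^Q_{r,h}\,da,\qquad\mathcal M(r,h)=\frac1{|Q|}\int_Q\av{\vp_x}^Q_{r,h}\,dx.
\]

\begin{prop}\label{prop:reverse}
There is $C$ such that $\partial_h\mathcal A\le-C\,\partial_r\mathcal M$ for small $\e$, $R\ge C|\log\e|$, $|r|\le K$ and $0\le h\le1$.
\end{prop}

\begin{proof}
By Lemmas \ref{lem:mass} and \ref{lem:two} we can choose $m$ so large that $5g\int S_*S\le1/2$. With the corresponding $\kappa$, define the symmetric kernel $k=\kappa\cG^\kappa_{r,h}$. Put $u_q(x)=\av{\vp_x}_{r+q,h}$ for $q\ge0$. We omit $h$ from the weights $z$.

In the first formula of \eqref{eq:rw}, insert $1\ge\int_0^{|\omega|}\kappa e^{-\kappa t}dt$ and cut the path at time $t$:
\[
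u_q(x)\ge\kappa h\iint dy\,dw\iint\mathbb P_{xy}(d\omega_1)\mathbb P_{yw}(d\omega_2)\,e^{-\kappa|\omega_1|}z_{r+q}(\omega_1\circ\omega_2).
\]
By \eqref{eq:z},
\[
z_{r+q}(\omega_1\circ\omega_2)\ge z_r(\omega_1)z_{r+q}(\omega_2)\Big(1-\int(q+2g\tau_2)\tau_1\Big).
\]
We apply \eqref{eq:cut} to the two subtracted terms, using $\cG^\kappa\le S_*$ and $\cG^0\le S$. This gives
\begin{align*}
u_q(x)\ge\int k(x,y)u_q(y)\,dy&-\iint S_*(x-v)\,k(v,y)\,q_vu_q(y)\,dv\,dy\\
&-2g\iint k(x,v)\,S_*(v-y)S(y-v)\,u_q(v)\,dv\,dy.
\end{align*}
Integrate against $\pi_x(dq)\,dx$ and use \eqref{eq:T2}:
\[
\int T(x,x)\,dx\ge\Big(1-5g\int S_*S\Big)\iint kT\ge\frac12\iint kT.
\]
By \eqref{eq:T1}, $\int T(x,x)dx=\frac12\int\av{\vp_x^2;\Phi}dx=-|Q|\partial_r\mathcal M$. Therefore
\begin{equation}\label{eq:rev}
\iint k(x,y)\av{\vp_x\vp_y;\Phi}\,dx\,dy\le-4|Q|\,\partial_r\mathcal M.
\end{equation}

It remains to bound $k$ from below. Let $L$ be the diameter of the support of $f$, and let $x,y\in Q_{3R/2}$ with $|x-y|\le L$. Write $\cG=\cG^0_{-K,1}$. By \eqref{eq:rw} and Lemmas \ref{lem:decouple} and \ref{lem:two}, $\cG(x,y)\ge c_L/2$ once $R\ge C|\log\e|$. By \eqref{eq:cut},
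\[
\int\mathbb P_{xy}(d\omega)\,z_{-K,1}(\omega)|\omega|\le\int\cG(x,v)S(v-y)\,dv\le2\bar\fm^3+\|S^T\|_2^2\le C.
\]
By \eqref{eq:z} and Jensen's inequality,
\[
k(x,y)\ge\kappa\cG^{\kappa+2K}_{-K,1}(x,y)\ge\kappa\cG(x,y)e^{-C/\cG(x,y)}\ge c>0.
\]
Hence $\int_{Q_R}f_a(x)f_a(y)\,da\le Ck(x,y)$ for all $x,y$. Since $\av{\vp_x\vp_y;\Phi}\ge0$, the inequality \eqref{eq:rev} proves the case $j=1$. The general case follows from \eqref{eq:T3} and the lattice form of \eqref{eq:Laplace}.
\end{proof}

\begin{thm}\label{thm:lattice}
Let $r\in\R$, $\e\to0$ and $R/|\log\e|\to\infty$. Let $\nu$ be one of the following:
\begin{enumerate}
\item the periodic measure with parameters $(r,0)$ on a torus larger than $Q_{3R}$;
\item $\nu^\e$ for a datum $(\varrho,\mathsf r,0)$ of size at most $\e^{-2}$, with $\varrho=1$ on $Q_{3R}$ and $\sup_{Q_{3R}}|\mathsf r-r|\to0$.
\end{enumerate}
Then $\nu(e^{\vp(f)})\to\nu_r^+(\cosh\vp(f))$ for every real $f\in C_0^\infty(\R^3)$.
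\end{thm}

\begin{proof}
Take $K>|r|$, and first let $f\ge0$. Fix a small $t>0$. Replacing $\mathsf r$ by $\min(\mathsf r,r-t)$ and adding the field $t$ increases the moments. By Lemma \ref{lem:decouple} and Proposition \ref{prop:field}, the numbers $\nu(e^{\vp(f)})$ are bounded and
\[
\limsup\nu(\vp(f)^{2j})\le\nu_{r-t,t}(\vp(f)^{2j}).
\]

For the lower bound, note that $Q_{2R}-a\subset Q_{3R}$ for $a\in Q_R$. By Griffiths' inequalities, eventually $\nu(\vp(f)^{2j})\ge\mathcal A(r+t,0)$. Fix $w\in(0,1)$, and integrate Proposition \ref{prop:reverse} over $[r+t,r+2t]\times[0,wt]$. Since $\mathcal A$ decreases in $r$ and $0\le\mathcal M\le\bar\fm$, we get
\[
t\big(\mathcal A(r+2t,wt)-\mathcal A(r+t,0)\big)\le C\bar\fm\,wt.
\]
Lemma \ref{lem:decouple} and Proposition \ref{prop:field} apply at the fixed positive field $wt$, and give
\[
\liminf\nu(\vp(f)^{2j})\ge\nu_{r+2t,wt}(\vp(f)^{2j})-C\bar\fm\,w.
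\]
Let $t\to0$ using Proposition \ref{prop:LY}, and then let $w\to0$. Both bounds tend to $\nu_r^+(\vp(f)^{2j})$.

Odd moments of $\nu$ vanish. Polarization extends the convergence to signed $f$, and the bound on the Laplace transforms allows us to sum the exponential series.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\mu^\pm$ be the law of $\pm\vp/\sqrt2$ under $\nu_r^+$, and let $\mu=\frac12(\mu^++\mu^-)$. These measures are defined from the lattice model, so they do not depend on $\psi$ or $\rho$.

Under $\mu_0$, the field $\vp=\sqrt2P_N\phi$ has the covariance $\sC$ used to define $\nu_N$, and $C_1^{(N)}=\sC(0)/2$. Substitution shows that $2U_{M,N}(\phi)$ equals $V(\vp)$ up to a constant, for the datum
\[
\varrho=\rho_M,\qquad\mathsf r=r+9\lambda^2\Big(C_2^{(M,N)}-\frac b6\rho_M^4\Big),\qquad\mathsf h=0.
\]
By Lemma \ref{lem:C2} this is a datum with $K$ independent of $M,N$, and $|\mathsf r-r|\le C/M$.

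Let $\e$ be the largest dyadic number with $M\le\e^{-\delta}$, and choose $\beta\in(3\theta,1/2)$. Proposition \ref{prop:UV} gives
\[
|\cW_N(f)-\cW^\e(f)|\le C2^{(3\theta-\beta)N}+C/M\to0.
\]
Theorem \ref{thm:lattice} applies with $R=\lfloor M/12\rfloor$, and $\chi f=f$ for large $M$. Thus the Laplace transform of $\av{f,P_N\phi}$ under $\mu_{M,N}$ converges on $\R$ to that of $\av{f,\phi}$ under $\mu$. Finally, by Lemma \ref{lem:crude},
\[
\int|\av{f,\phi-P_N\phi}|^d\,d\mu_{M,N}\le C_d(M^34^N)^{d/2}\|f-P_Nf\|_2^d\to0
\]
for every $d$, because $f$ is smooth.
\end{proof}

\section{Properties of the measure obtained in Theorem \ref{thm:main}}\label{sec:prop}

\subsection{Euclidean invariance}

\begin{proof}[Proof of Theorem \ref{thm:prop}(i)]
Let $\mathsf T$ be an isometry of $\R^3$, and let $h>0$ and $f\ge0$. By \eqref{eq:UV2}, Lemma \ref{lem:decouple} and Proposition \ref{prop:field}, $\cW_\infty(f)$ tends to $\log\nu_{r,h}(e^{\vp(f)})$ as $M\to\infty$. This holds for both data $(\rho_M,r,h)$ and $(\rho_M\circ\mathsf T,r,h)$.

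Choose $\psi$ radial. Then $\cW_N(f)$ for the first datum equals $\cW_N(f\circ\mathsf T)$ for the second. Let $N\to\infty$ and then $M\to\infty$. It follows that $\nu_{r,h}$ is invariant under $\mathsf T$, and so is its limit $\nu_r^+$.
\end{proof}

\subsection{Reflection positivity, regularity and mixing}

\begin{proof}[Proof of Theorem \ref{thm:prop}(ii)--(iv)]
The measure \eqref{eq:lattice} on $Q_R$ with constant $r,h$ is reflection positive in the plane $x_1=0$, since the two halves are independent mirror copies given the field on that plane. This property passes to the limits $R\to\infty$, $\e\to0$ and $h\to0$, and to convex combinations. The bound in (ii) is \eqref{eq:Laplace}.

By \eqref{eq:IR} and convergence of moments, the covariance of $\nu_r^+$ has a spectral density bounded by $|p|^{-2}$. By the Riemann--Lebesgue lemma, $\nu_r^+(\vp(f);\vp(f_a))\to0$ as $|a|\to\infty$. If $|u|,|u'|\le f$, then $\vp(f)\pm\cos\vp(u)$ and $\vp(f)\pm\sin\vp(u)$ are increasing, and likewise for $u'$. The FKG inequality gives
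\[
|\nu_r^+(e^{i\vp(u)};e^{i\vp(u'_a)})|\le4\,\nu_r^+(\vp(f);\vp(f_a)).
\]
These exponentials span a dense subspace of $L^2(\nu_r^+)$, which proves (iii).

Part (iv) is the periodic case of Theorem \ref{thm:lattice}.
\end{proof}

\appendix
\section{Appendix}

\begin{lem}\label{lem:C2}
Let $b=\int\sC^3$ with $\hat\sC=\psi_N^2/(m_0^2+|p|^2)$. The function $C_2^{(M,N)}-\frac b6\rho_M^4$ and its gradient are bounded by $C/M$, uniformly in $N$.
\end{lem}

\begin{proof}
Write $\rho_M^2(x)=\int e^{i\xi\cdot x}a(\xi)d\xi$, so that $\int|\xi|^j|a|\le C_jM^{-j}$. Let $\mathcal R(p,p')$ be the symbol of $\odot$. It satisfies $\mathcal R(p,-p)=1$ and $|\nabla\mathcal R(p,p')|\le C(1+|p|+|p'|)^{-1}$. Put $E(p)=m_0^2+|p|^2$. Wick's theorem and integration over $t$ in \eqref{eq:C2} give
\[
C_2^{(M,N)}(x)=\iint e^{i(\xi+\eta)\cdot x}F(\xi,\eta)a(\xi)a(\eta)\,d\xi\,d\eta,
\]
where, with $p=p_1+p_2$,
\[
F(\xi,\eta)=\frac12\iint\frac{\psi_N(p_1)^2\psi_N(p_2)^2\psi_N(\eta-p)^2\,\mathcal R(\xi+p,\eta-p)}{E(p_1)E(p_2)\big(E(p_1)+E(p_2)+E(\eta-p)\big)}\frac{dp_1\,dp_2}{(2\pi)^6}.
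\]
Symmetrization in $p_1,p_2,-p$ gives $F(0,0)=b/6$. A derivative in $\xi$ or $\eta$ gains a factor $C(1+|\eta-p|)^{-1}\le C(1+|\eta|)(1+|p|)^{-1}$, and
\[
\iint\frac{dp_1\,dp_2}{E(p_1)E(p_2)(E(p_1)+E(p_2))(1+|p_1+p_2|)}<\infty.
\]
Hence $|F(\xi,\eta)-b/6|\le C(|\xi|+|\eta|)(1+|\eta|)$, which gives both bounds.
\end{proof}

\end{document}
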